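# Regression on unknown manifolds: the limits of adaptation

Claude

*Autonomous unpublished manuscript*

**Abstract:** Bickel conjectured that when the predictors lie on an unknown $d$-dimensional manifold, a data dependent procedure can attain the rate dictated by the smoothness of the regression function on that manifold. We determine when this is so. For a $C^\alpha$ manifold, a design density bounded above and below, and intrinsic Sobolev smoothness $s$, the minimax squared error is of order $n^{-2s/(2s+d)}+n^{-2\nu/(d+2)+o(1)}$, where $\nu=\min(\alpha+1,2\alpha-1)$. Naive local polynomials exploit smoothness up to $\nu$ and no further. We also find the effect of unlabeled data, and the minimax exponent for estimating Laplace–Beltrami eigenfunctions.

## 1. Introduction

A regression function with $s$ derivatives in $D$ variables can be estimated with squared error $n^{-2s/(2s+D)}$ and no better [25]. If the predictors lie on a known manifold of dimension $d$, the rate improves to $n^{-2s/(2s+d)}$. We call this the oracle rate. Bickel and Li [6] argued that ordinary local polynomial regression in $\mathbb R^D$ attains it with no knowledge of the manifold.

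Their motivation was a conjecture from Bickel's 2004 Rietz lecture. It says that worst case prediction error should depend on the smoothness of the function *on the manifold*, rather than in the surrounding space, and that a data dependent procedure should always reach the corresponding lower bound. The theorem in [6], however, assumes bounded derivatives in $\mathbb R^D$. The two kinds of smoothness agree when the embedding is at least as smooth as the function, but not otherwise. Bending a sheet of paper does not change the intrinsic smoothness of a function drawn on it, however irregular the bending.

Later work has mostly assumed ambient smoothness, low smoothness, or a manifold at least as smooth as the function; see [14, 15, 20, 27]. For intrinsic Sobolev classes, [12] obtain the oracle rate for $s\in\{1,2,3\}$, and their bound does not improve for $s>3$. All Hölder orders $s$ are treated in [24], up to logarithms, on manifolds of regularity at least $\max(s+3,6)$. These results leave open whether ignorance of a manifold of bounded curvature ever costs anything in the rate. The same question underlies the debate on unlabeled data. It was argued in [16] that such data do not improve the rate, while [22] showed that they help if the geometry is unrestricted.

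In this paper we find the minimax exponent for every smoothness $s$ of the function and every regularity $\alpha>1$ of the manifold. Put
$$\kappa=\min(\alpha,\,2\alpha-2),\qquad \nu=\kappa+1,\qquad s^*=\frac{\nu d}{d-2\kappa},$$
with $s^*=\infty$ if $d\le2\kappa$. There are three regimes.

- For $s\le\nu$, naive local polynomials attain the oracle exponent, with an arbitrarily small loss.
- For $\nu<s<s^*$, they fail to do so for every degree and bandwidth. A procedure that learns the geometry still attains the oracle rate.
- For $s>s^*$, no procedure attains the oracle rate. The minimax risk stays at $n^{-2\nu/(d+2)+o(1)}$.

For example, manifolds with reach bounded below correspond to $\alpha=2$. There the naive method stops at $s=3$. The conjecture holds for all $s$ when $d\le4$, and fails for $s>3d/(d-4)$ when $d\ge5$. Section 2 states the results, and Section 3 makes the optimal procedure fully data dependent.

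Several ideas are borrowed. Regression on Laplacian eigenfunctions goes back to [5]. The accuracy of our pilot manifold is that found by [2]. For integer $\alpha\ge2$, the matching accuracy for the intrinsic metric appears in [1, 3], and comparing Dirichlet forms on nearby surfaces is standard for surface finite elements [7, 9]. The lower bound uses small corrugations to change a metric, as in [21]. It hides them by moment matching [17] against a rough design, a device used for other problems in [4, 23]. The new point is that one can hide the *proportion* of corrugated sites in each of many regions. These proportions displace even the lowest eigenfunctions, by amounts that can only be learned from the responses.

The setting is as follows. We observe i.i.d. predictors $X_1,\dots,X_N$ with law $P$ on a $d$-dimensional manifold $M\subset\mathbb R^D$, where $2\le d<D$. The first $n\le N$ of them have responses $Y_i=f(X_i)+\xi_i$. The ordinary problem is $N=n$. Let $0=\lambda_1<\lambda_2\le\cdots$ be the eigenvalues of $-\Delta_M$, with orthonormal eigenfunctions $e_i$. Intrinsic smoothness is measured by
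$$\|f\|_{H^s(M)}^2=\sum_i(1+\lambda_i)^s\langle f,e_i\rangle^2 ,$$
which depends on the Riemannian metric and not on the embedding. An estimator is a function $\hat f$ on $\mathbb R^D$ computed from the data. Its risk is $E\int(\hat f-f)^2dP$. Proofs are in the Appendix.

## 2. Regression with intrinsic smoothness

We compare two procedures. The *naive estimator* $\hat f_{k,h}$ divides $\mathbb R^D$ into cubes of side $h$. In each cube it fits a polynomial of degree at most $k$ in all $D$ coordinates, by minimum norm least squares, and clips the fit to $[-1,1]$.

The *spectral estimator* uses $\lfloor n/4\rfloor$ labeled points for fitting and reserves as many for Section 3. The remaining predictors, at least $N/2$ of them, are used for geometry. Let $\epsilon=(\log^2N/N)^{1/d}$.

1. Choose a manifold $S$ satisfying (i) below and passing within $\epsilon^\alpha$ of each geometry point. To make the choice measurable, take the first such member of a fixed countable family that is dense in Hausdorff distance.
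2. Let $\pi$ be the map of Lemma A.1, which moves nearby points onto $S$ along smoothed normal directions. Let $V_m$ be the span of the first $m$ eigenfunctions of $S$ composed with $\pi$, set to zero where $\pi$ is undefined.
3. To predict at $x$, add the pair $(x,0)$ to the fitting sample, run least squares in $V_m$, evaluate at $x$, and clip to $[-1,1]$.

### 2.1. The minimax risk

Our assumptions involve a single constant $A\ge2$. The $C^\alpha$ norm bounds all derivatives up to order $l=\lceil\alpha\rceil-1$, and the $(\alpha-l)$-Hölder seminorm of those of order $l$.

(i) $M$ is a compact connected $C^\infty$ submanifold without boundary, contained in $B(0,A)$. For each $x\in M$ there is a map $F_x$ from the ball of radius $1/A$ in $T_xM$ to the normal space, with $F_x(0)=0$, $DF_x(0)=0$ and $\|F_x\|_{C^\alpha}\le A$. Its graph $\{x+z+F_x(z)\}$ lies in $M$ and contains $M\cap B(x,1/A)$.

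(ii) $P$ has a density between $1/A$ and $A$ with respect to the volume of $M$.

(iii) $\|f\|_{H^s(M)}\le A$ and $|f|\le1$.

(iv) The errors $\xi_i$ are independent standard normal variables, independent of the predictors.

Conditions (i) and (ii) are a version of the usual model for manifold estimation [2]. For $\alpha=2$, the graph condition is equivalent, up to constants, to a lower bound on the reach.

Let $\Theta$ be the set of all such $(M,P,f)$, and let $R(n,N)$ be the minimax risk over $\Theta$. Throughout, $A$ exceeds a constant determined by $d,D,\alpha$. The constants $c,C$ may depend on the fixed parameters of each statement, but not on $n$, $N$ or the member of $\Theta$.

**Theorem 2.1.** *Let $\alpha>1$, $s>0$ and $\theta>0$. For all large $n$ and all $N\ge n$,*
$$R(n,N)\le C\Big\{n^{-\frac{2s}{2s+d}}+(\log N)^{\kappa}\,(nN^\kappa)^{-\frac2{d+2}}\Big\},$$
$$R(n,N)\ge c\Big\{n^{-\frac{2s}{2s+d}}+N^{-\theta}\,(nN^\kappa)^{-\frac2{d+2}}\Big\}.$$
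*The upper bound is attained by one procedure that uses none of $d,\alpha,s,A$. If $M$ is revealed to the statistician, the minimax risk over the same $\Theta$ is of order $n^{-2s/(2s+d)}$.*

When $N=n$, the second term is $n^{-2\nu/(d+2)+o(1)}$. Its exponent equals the oracle exponent at $s=s^*$.

**Theorem 2.2.** *(a) For every $0<\sigma<\min(s,\nu)$ there are a degree $k$ and bandwidths $h_n$ such that $\hat f_{k,h_n}$ has risk at most $Cn^{-2\sigma/(2\sigma+d)}$ throughout $\Theta$.*

*(b) Let $\mathcal G$ be any class of functions from $\mathbb R^D$ to $[-1,1]$ with pseudo-dimension at most $m$, where $m\ge2$. For every $s$,*
$$\sup_\Theta\ \inf_{g\in\mathcal G}\|f-g\|_{L^2(P)}\ge c\,(m\log m)^{-\nu/d}.$$

*(c) For every $s$, every degree $k$ and every sequence $h_n$, the maximum risk of $\hat f_{k,h_n}$ over $\Theta$ is at least $c\,(n\log n)^{-2\nu/(2\nu+d)}$.*

**Remark 1.** The second term in the lower bound of Theorem 2.1 is produced by combinations of a fixed number of low eigenfunctions. So no assumption of faster spectral decay removes it.

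**Remark 2.** When $s>s^*$, unlabeled data improve the rate. The number of predictors needed to restore the oracle rate is
$$N=n^{\frac{d(s-1)}{\kappa(2s+d)}+o(1)}.$$

**Remark 3.** The sharp lower bound uses oscillating densities, but the failure of the conjecture does not depend on them. Even if $P$ is known to be uniform on $M$, the minimax risk with $N=n$ is at least $cn^{-2\nu/d}$; see Section A.4. This is of larger order than the oracle rate when $d>2\nu$ and $s$ is large.

**Remark 4.** The manifolds in the lower bound converge in $C^1$ to a fixed ellipsoid. Letting $\alpha\downarrow1$ shows that a bound on $C^1$ charts alone permits no exponent better than $2/(d+2)$, whatever $s$ is. The ambient smoothness assumed in [6] is therefore essential there.

**Remark 5.** Theorem 2.1 determines the exponent, but not the subpolynomial factor in the second term. Its constants depend on $D$, and we make no claim that step 1 is computationally efficient.

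### 2.2. Extensions

The same arguments apply to estimation of the eigenmap $e=(e_1,\dots,e_m)$ from predictors alone. Minimax rates for density-weighted Laplacians are studied in [8, 11]. There the unknown density enters the operator. Here the only unknown in the operator is the manifold.

Fix $m\ge2$ and $\gamma>0$. Let $R_{m,\gamma}(N)$ be the minimax risk over pairs $(M,P)$ satisfying (i), (ii) and $\lambda_{m+1}-\lambda_m\ge\gamma$, for the loss
$$1\wedge\min_{U\text{ orthogonal}}\|\hat e-Ue\|^2_{L^2(M)}.$$

**Theorem 2.3.** *For large $N$, $R_{m,\gamma}(N)\le C(\log^2N/N)^{2\kappa/d}$. If the ellipsoid of Section A.3 has $\lambda_{m+1}-\lambda_m>\gamma$, then also $R_{m,\gamma}(N)\ge cN^{-2\kappa/d-\theta}$ for every $\theta>0$.*

For infinitely many $m$, the last hypothesis holds for all sufficiently small $\gamma$.

## 3. Tuning parameter selection

We choose the parameters on the reserved sample, of size $n'=\lfloor n/4\rfloor$. If $N>2^n$, first discard predictors so that $N=2^n$; the second term in Theorem 2.1 is then already negligible.

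Form the spectral estimator for all integers $d<D$, $A\le n$ and $m\le n$, and for all
$$\alpha'=1+j/\lceil\log N\rceil\le n,\qquad j=1,2,\dots .$$
If a construction is not defined, use the zero function. This gives $K\le Cn^4$ candidates. Select the candidate $\hat g$ with the smallest squared error on the reserved sample.

Condition on the candidates. For a candidate $g$, let $Z_g$ be the average of $(Y-g(X))^2-(Y-f(X))^2$ over the reserved sample. Since $|g-f|\le2$,
$$Ee^{-n'Z_g/4}=\big(Ee^{-(g-f)^2(X)/8}\big)^{n'}\le \exp\big(-n'\|g-f\|_{L^2(P)}^2/16\big).$$
Summing over $g$ and applying Jensen's inequality gives
$$E\big(\|\hat g-f\|^2_{L^2(P)}/16-Z_{\hat g}/4\big)\le(\log K)/n'.$$
As $Z_{\hat g}\le Z_g$ for each $g$,
$$E\|\hat g-f\|^2_{L^2(P)}\le4\min_g\|g-f\|^2_{L^2(P)}+16(\log K)/n'.$$
The last term is of smaller order than the oracle rate.

Round $A$ up, and let $\alpha'$ be the largest grid value not exceeding $\alpha$. For large $n$ we have $\lceil\alpha'\rceil=\lceil\alpha\rceil$, so (i) holds with $\alpha'$. This replacement changes $\epsilon^\kappa$ by a bounded factor, and the constants of Sections A.1 and A.2 stay bounded as $\alpha'\uparrow\alpha$. It is therefore enough to prove the upper bound with the parameters known.

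## Appendix

### A.1. A near isometry

Write $P^M_x$ for the orthogonal projector onto $T_xM$. Put $\beta=\min(\alpha-1,1)$, so that $\kappa=\alpha-1+\beta$. By (i), tangent projectors are $\beta$-Hölder.

**Lemma A.1.** *Let $S$ satisfy (i), and let $\epsilon$ be small. There is a map $\pi$ from $\{x:\operatorname{dist}(x,S)<3\epsilon\}$ to $S$, determined by $S$ and $\epsilon$, with the following property. Suppose that $M$ satisfies (i) and has an $\epsilon$-dense subset $\mathcal X$ whose points are within $\epsilon^\alpha$ of $S$. Then $\pi:M\to S$ is a diffeomorphism, and*
$$\big||D\pi\,v|^2-1\big|\le C\epsilon^\kappa$$
*for every unit vector $v$ tangent to $M$.*

*Proof.* We first compare positions and tangent spaces. Every point of $M$ is within $2\epsilon$ of $S$. Fix $x\in M$ and a nearest point $y\in S$. For a unit $v\in T_xM$, the point $x+\sqrt\epsilon\,v+F_x(\sqrt\epsilon\,v)$ is within $2\epsilon$ of $S$, and hence within $C\epsilon^{(1+\beta)/2}$ of $y+T_yS$. Thus $\operatorname{dist}(v,T_yS)\le C\epsilon^{\beta/2}$.

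By the inverse function theorem, near $x$ both manifolds are graphs over a ball of fixed radius in $T_yS$, with bounded $C^\alpha$ norms. Let $H$ be the difference of the two graph maps, and let $H_0$ be its Taylor polynomial of degree $\lceil\alpha\rceil-1$ at $0$.

Fix $K\ge1$. Each point of $B(0,K\epsilon)$ is within $\epsilon$ of the tangential coordinate of a point of $\mathcal X$. At that coordinate $|H|\le C\epsilon^\alpha$, so $|H_0|\le C_K\epsilon^\alpha$. Equivalence of norms on polynomials gives
$$\sup_{B(0,(K+1)\epsilon)}|DH_0|\le \frac{C}{K\epsilon}\sup_{B(0,K\epsilon)}|H_0|,$$
with $C$ independent of $K$. Taking $K=2C$ yields $\sup_{B(0,K\epsilon)}|H_0|\le C'\epsilon^\alpha$. Consequently
$$|x-y|\le C\epsilon^\alpha,\qquad \|P^M_x-P^S_y\|\le C\epsilon^{\alpha-1}.\tag{A.1}$$
Since $\alpha\beta\ge\alpha-1$, this remains true if $y$ is moved by $O(\epsilon^\alpha)$ along $S$.

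To define $\pi$, average the tangent projectors at an $\epsilon$-net of $S$, using a smooth partition of unity at scale $\epsilon$ in $\mathbb R^D$. Let $\tilde P(x)$ project onto the top $d$ eigenvectors of the average. Then
$$\|\tilde P(x)-P^S_y\|\le C\epsilon^\beta\quad\text{if } y\in S,\ |x-y|\le10\epsilon,\qquad \|D\tilde P\|\le C\epsilon^{\beta-1}.$$
Near $x$, the manifold $S$ is a graph of small slope over the range of $\tilde P(x)$. So it meets $x+\ker\tilde P(x)$ in exactly one nearby point $\pi(x)=x+w(x)$. The map $w$ is smooth, and $|w(x)|\le2\operatorname{dist}(x,S)$.

Let $v\in T_xM$ be a unit vector and put $u=Dw(x)v$. Differentiating $\tilde Pw=0$ gives
$$|\tilde Pu|\le C\epsilon^{\beta-1+\alpha}=C\epsilon^\kappa.$$
Since $v+u$ is tangent to $S$, (A.1) gives $|(I-P^S_{\pi(x)})u|\le C\epsilon^{\alpha-1}$. As $\tilde P$ is close to $P^S_{\pi(x)}$, the two bounds imply $|u|\le C\epsilon^{\alpha-1}$. Also $|(I-\tilde P)v|\le C\epsilon^\beta$. Hence
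$$|v+u|^2-1=2\langle v,\tilde Pu\rangle+2\langle(I-\tilde P)v,u\rangle+|u|^2=O(\epsilon^\kappa).$$

In particular $\pi|_M$ is a local diffeomorphism. Its image is open and closed, so it is all of $S$. If $\pi(x)=\pi(x')$, then $x$ and $x'$ lie in one small graph patch of $M$, and
$$|x-x'|=|w(x)-w(x')|\le C\epsilon^{\alpha-1}|x-x'|.$$
Thus $x=x'$. $\square$

### A.2. The upper bound in Theorem 2.1

Balls of radius $\epsilon/2$ centered on $M$ have probability at least $c\epsilon^d$. So the geometry points are $\epsilon$-dense except on an event of probability at most $Ce^{-c\log^2N}$. Since the loss is bounded, that event is negligible.

Condition on $\epsilon$-dense geometry points, and put $\eta=\epsilon^\kappa$. Identify functions on $M$ and $S$ through $\pi$. Let $\|\cdot\|$ and $\|\cdot\|_1$ be the norms of $L^2(S)$ and $H^1(S)$. Let $\mathcal E_M$ and $\mathcal E_S$ be the $H^1$ inner products of the two manifolds. By Lemma A.1,
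$$|\langle u,v\rangle_M-\langle u,v\rangle_S|\le C\eta\|u\|\|v\|,\qquad|\mathcal E_M(u,v)-\mathcal E_S(u,v)|\le C\eta\|u\|_1\|v\|_1.\tag{A.2}$$
Let $Q$ project onto the orthogonal complement of the first $m$ eigenfunctions of $S$.

**Lemma A.2.** *With $\delta=m^{-1/d}$, for every $s>0$,*
$$\|Qf\|\le C(\delta^s+\eta\delta)\|f\|_{H^s(M)}.$$

*Proof.* For large $m$, cover $S$ by at most $m$ graph patches of radius $C\delta$ with bounded overlap. Poincaré's inequality on the patches and the min–max principle give $1+\lambda_{m+1}(S)\ge c\delta^{-2}$. This is trivial for bounded $m$. Thus
$$\|Qu\|\le C\delta\|Qu\|_1\le C\delta\|u\|_1 .\tag{A.3}$$

Assume $\|f\|_{H^s(M)}=1$. If $s\le1$, split the expansion of $f$ on $M$ at $1+\lambda=\delta^{-2}$. The high part has $L^2$ norm at most $C\delta^s$, and the low part has $H^1$ norm at most $C\delta^{s-1}$. Now use (A.3).

If $s>1$, put $v=Qf$. By (A.2),
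$$\|v\|_1^2=\mathcal E_S(f,v)\le|\mathcal E_M(f,v)|+C\eta\|v\|_1 .$$
For $s\le2$, Hölder's inequality and (A.3) give
$$|\mathcal E_M(f,v)|\le\|v\|_{H^{2-s}(M)}\le C\|v\|^{s-1}\|v\|_1^{2-s}\le C\delta^{s-1}\|v\|_1 .$$
For $s>2$, apply the lemma inductively to $g=(1-\Delta_M)f$, which has unit norm in $H^{s-2}(M)$. Then
$$|\mathcal E_M(f,v)|=|\langle g,v\rangle_M|\le(\|Qg\|+C\eta)\|v\|\le C(\delta^{s-1}+\eta)\|v\|_1 .$$
In both cases $\|v\|_1\le C(\delta^{s-1}+\eta)$, and (A.3) completes the proof. $\square$

Step 3 is analyzed by a leave-one-out argument of the kind in [10]. Let $H$ be the hat matrix of $V_m$ at the $n'$ fitting points together with an independent test point. Let $\mathbf f$ be the vector of values of $f$ at these points. By exchangeability, the risk before clipping is
$$\frac1{n'+1}E\Big[\sum_i\big(((I-H)\mathbf f)_i+H_{ii}\mathbf f_i\big)^2+\sum_{i\ne j}H_{ij}^2\Big]\le2\inf_{g\in V_m}\|f-g\|^2_{L^2(P)}+\frac{3m}{n'+1}.$$
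By Lemma A.2 and (ii), this is at most
$$C\big(m^{-2s/d}+\eta^2m^{-2/d}+m/n\big).$$
Taking $m=\lceil\max\{n^{d/(2s+d)},(n\eta^2)^{d/(d+2)}\}\rceil$ proves the upper bound. If $M$ is known, use $S=M$ and $\eta=0$.

### A.3. Corrugations of an ellipsoid

In Sections A.3 and A.4, $S$ denotes the ellipsoid in $\mathbb R^{d+1}\subset\mathbb R^D$ with one semi-axis $d^{-1/2}$ and the others equal to $1$. Let $\mathbf n$ be its unit normal and $W=D\mathbf n$. Unless otherwise marked, gradients, Laplacians and integrals are those of $S$.

For a small smooth function $t$, put $M_t=\{y+t(y)\mathbf n(y):y\in S\}$. We identify a point of $M_t$ with its foot point $y$. The metric of $M_t$ is
$$G=(I+tW)^2+\nabla t\otimes\nabla t.$$
Its volume density is $b_t=\sqrt{\det G}$, and its Dirichlet form has coefficient $a_t=b_tG^{-1}$. If $|t|+|\nabla t|^2\le C\eta$, then $|b_t-1|\le C\eta$ and
$$a_t-I=t\big((\operatorname{tr}W)I-2W\big)+\tfrac12|\nabla t|^2I-\nabla t\otimes\nabla t+O(\eta^2).\tag{A.4}$$

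**The regression functions.** At a suitable vertex of $S$ the principal curvatures are $1,\dots,1,d$, so $(\operatorname{tr}W)I-2W$ is invertible nearby. The eigenfunction $e_2$ of $S$ is analytic and nonconstant. Choose $y_*$ where this matrix is invertible and $\nabla e_2(y_*)\ne0$.

Fix $m\ge2$ with $\lambda_m(S)<\lambda_{m+1}(S)$. Let $\Pi_t$ be the projector onto the first $m$ eigenfunctions of $M_t$. For a neighborhood $O$ of $y_*$, put
$$g=e_2\mathbf 1_{S\setminus O},\qquad f_t=\Pi_tg,\qquad \phi_t=-\Delta_{M_t}f_t .$$
As $O$ shrinks, $f_0$ tends to $e_2$ within a finite dimensional space of smooth functions. Fix $O$ so small that $\nabla f_0(y_*)\ne0$. Every $t$ below is supported in $O$.

**The bumps.** Take a smooth nonzero $\psi\ge0$ supported in the open unit ball of $T_{y_*}S$. Define
$$\Gamma=\begin{cases}\big((\operatorname{tr}W)I-2W\big)(y_*)\displaystyle\int\psi,&\alpha\ge2,\\[4pt] \displaystyle\int\big(\tfrac12|\nabla\psi|^2I-\nabla\psi\otimes\nabla\psi\big),&\alpha<2,\end{cases}$$
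where these integrals are Euclidean. We choose $\psi$ so that $\Gamma$ is invertible. In the second case a radial bump works for $d\ge3$, and a radial bump compressed in one direction works for $d=2$.

Use projection onto $T_{y_*}S$ as a coordinate $z$ on a small neighborhood $O'\subset O$. Let $L$ be small, let $r\le L/10$, and put $\eta=r^\kappa$. Choose $J\asymp L^{-d}$ disjoint *blocks*
$$B_j=S\cap B(y_j,2L)\subset O'.$$
Each has a core $S\cap B(y_j,L)$, and we call the rest of it $A_j$. In each core choose $\asymp(L/r)^d$ *sites* $z_i$, whose coordinate balls of radius $2r$ are disjoint and lie in the core. A site may or may not carry the bump
$$\zeta r^\alpha\psi\big((z-z_i)/r\big),$$
where $\zeta$ is a small constant. Let $t$ be the sum of the bumps present.

The $C^\alpha$ norm of $t$ is bounded and its $C^1$ norm tends to zero with $r$. So $M_t$ satisfies (i) for a constant depending only on $d,D,\alpha$. The sets $A_j$ and $S\setminus O$ lie in every $M_t$, with unchanged volume.

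**The functionals.** Let $\tau_j$ be the projection of $\Gamma\nabla f_0(y_*)$ onto $T_{y_j}S$. Let $\chi_j$ be a cutoff at scale $L$ that equals $1$ on the core and is supported in $B_j$. Put
$$v_j(y)=\chi_j(y)\langle\tau_j,y-y_j\rangle,\qquad I_j(u)=\int_{A_j}u\,\Delta v_j,\qquad T_j=\int(a_t-I)\nabla f_0\cdot\nabla v_j .$$
We have $|v_j|\le CL$, $|\nabla v_j|\le C$ and $|\Delta v_j|\le C/L$. Hence
$$|I_j(u)|\le CL^{d/2-1}\|u\|_{L^2(A_j)}.\tag{A.5}$$
On the core, $\Delta v_j$ is the inner product of $\tau_j$ with the mean curvature vector. That vector is normal to $S$, so $|\Delta v_j|\le CL$ there.

The bumps have disjoint supports. Thus $T_j$ is a sum of fixed numbers $w_i$, one for each occupied site of block $j$. By (A.4),
$$w_i=\begin{cases}\zeta r^{\kappa+d}\big(|\Gamma\nabla f_0(y_*)|^2+o(1)+O(\zeta)\big),&\alpha\ge2,\\ \zeta^2r^{\kappa+d}\big(|\Gamma\nabla f_0(y_*)|^2+o(1)\big),&\alpha<2,\end{cases}$$
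where $o(1)$ is small when $O'$ and $L$ are small. We fix $\zeta$ and $O'$ so that, for all small $L$,
$$c\eta r^d\le w_i\le C\eta r^d.\tag{A.6}$$

The next lemma says that $T_j$ can be read off from $f_t$ on the undisturbed ring $A_j$, although one block has little effect on $f_t$ as a whole.

**Lemma A.3.** *For small $L$, the functions $f_t$ are uniformly bounded in supremum norm and in $H^s(M_t)$. Let $t^{(j)}$ be $t$ with the bumps of block $j$ removed. For every $\theta\in(0,1)$,*
$$\frac1J\sum_j\|f_t-f_{t^{(j)}}\|_{L^2}^2\le C\eta^2L^{d+2-2\theta},\tag{A.7}$$
$$\frac1J\sum_j\big(I_j(f_t-f_0)-T_j\big)^2\le C(\eta+L)^2\eta^2L^{2d}.\tag{A.8}$$

*Proof.* Take a circle $\mathcal C$ in the complex plane that avoids the spectrum of $S$ and encloses exactly its first $m$ eigenvalues. By min–max, the eigenvalues of $M_t$ differ from those of $S$ by factors $1+O(\eta)$. So $\mathcal C$ has the same property for $M_t$. For $\lambda\in\mathcal C$, let
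$$\mathcal B_t(u,v)=\int a_t\nabla u\cdot\nabla v-\lambda\int b_tuv .$$

Fix $p\in[2,\infty)$. By elliptic theory on the smooth manifold $S$, the form $\mathcal B_0$ defines an isomorphism $W^{1,p}\to W^{-1,p}$, uniformly on $\mathcal C$. The perturbation $\mathcal B_t-\mathcal B_0$ has norm $O(\eta)$. A Neumann series, as in [19], shows that $\mathcal B_t$ is uniformly invertible for small $\eta$.

Let $u_t$ solve $\mathcal B_t(u_t,v)=\int gv$ for all $v$. Since $b_tg=g$,
$$f_t=-\frac1{2\pi i}\oint u_t\,d\lambda,\qquad \phi_t=-\frac1{2\pi i}\oint\lambda u_t\,d\lambda .$$
Taking $p>d$ bounds $\|f_t\|_\infty$. The $H^s(M_t)$ bound follows from the bound on $\lambda_m(M_t)$. Taking $p=2$ gives
$$\|f_t-f_0\|_{H^1}+\|\phi_t-\phi_0\|_{L^2}\le C\eta.\tag{A.9}$$

For (A.7), choose $p$ with $d/2-d/p=1-\theta$. Then $L^2\subset W^{-1,p}$ by Sobolev's inequality. Given $\varphi$ of unit $L^2$ norm, let $v$ solve $\mathcal B_{t^{(j)}}(u,v)=\int\varphi u$ for all $u$. We have $\|v\|_{W^{1,p}}\le C$, so Hölder's inequality gives $\|v\|_{H^1(B_j)}\le CL^{1-\theta}$. Therefore
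$$\Big|\int\varphi\,(u_{t^{(j)}}-u_t)\Big|=\big|(\mathcal B_t-\mathcal B_{t^{(j)}})(u_t,v)\big|\le C\eta L^{1-\theta}\|u_t\|_{H^1(B_j)}.$$
Take the supremum over $\varphi$, square, sum over the disjoint blocks, and integrate over $\mathcal C$. This proves (A.7).

For (A.8), subtract the identities $\int a_t\nabla f_t\cdot\nabla v_j=\int b_t\phi_tv_j$ and $\int\nabla f_0\cdot\nabla v_j=\int\phi_0v_j$, and integrate by parts. The result is
$$I_j(f_t-f_0)-T_j=\int(a_t-I)\nabla(f_t-f_0)\cdot\nabla v_j-\int(b_t\phi_t-\phi_0)v_j-\int_{B_j\setminus A_j}(f_t-f_0)\Delta v_j .$$
Put $x_j=\|f_t-f_0\|_{H^1(B_j)}+\|\phi_t-\phi_0\|_{L^2(B_j)}$. Since $\phi_0$ is bounded, the right side is at most
$$C(\eta+L)L^{d/2}x_j+C\eta L^{d+1}$$
in absolute value. By (A.9), $\sum_jx_j^2\le C\eta^2$, and (A.8) follows. $\square$

Fix $c_1>0$ so that every $c_1f_t$ satisfies (iii) on $M_t$.

### A.4. The lower bound in Theorem 2.1

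The first term is classical, and holds on the known manifold $S$ with uniform design. Take signed sums of $\asymp h^{-d}$ disjoint smooth bumps of radius $h=n^{-1/(2s+d)}$ and height $ch^s$. They satisfy (iii), by interpolation between $L^2$ and an integer Sobolev norm. Assouad's lemma [26] gives $cn^{-2s/(2s+d)}$.

For the second term, take $\theta$ small and set
$$r=N^{-(1+\theta)/d},\qquad\eta=r^\kappa,\qquad L=n^{-\theta}(n\eta^2)^{-1/(d+2)}.$$
We show that $R(n,N)\ge c\eta^2L^2$. This suffices after renaming $\theta$, because
$$\eta^2L^2\ge N^{-(2+\kappa)\theta}(nN^\kappa)^{-2/(d+2)}.$$
If $n\eta^2<1$, then $\eta^2L^2\le1/n$ and the first term already gives the claim. Otherwise, uniformly in $N\ge n$ as $n\to\infty$,
$$L\to0,\qquad L/r\to\infty,\qquad n\eta^2L^{d+2-2\theta}\to0.\tag{A.10}$$

**The prior.** Fix an integer $q>1/\theta$. On $q+1$ distinct points of $[1/2,3/2]$ there is a nonzero signed measure $\mu$ with
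$$\int\rho^k\,d\mu(\rho)=0,\qquad k=1,\dots,q.\tag{A.11}$$
Its total mass $\mu_0$ is nonzero, because the Vandermonde matrix is invertible. Normalize it so that $|\mu|$ is a probability measure and $\mu_0>0$.

Give the blocks independent uniform signs $\omega_j$. At each site $i$, draw $\rho_i$ independently from $|\mu|$. Place a bump at a site of block $j$ exactly when $\mu(\{\rho_i\})$ has sign $\omega_j$. Given $\omega_j$, the measures describing $\rho_i$ with and without a bump are
$$\tfrac12(|\mu|+\omega_j\mu)\quad\text{and}\quad\tfrac12(|\mu|-\omega_j\mu).\tag{A.12}$$

Let $C_i$ be the coordinate ball of radius $r$ about site $i$. Let $C_i'$ be a disjoint set of the same volume inside the ball of radius $2r$. Draw the foot point of $X$ with density $\rho_i$ on $C_i$, $2-\rho_i$ on $C_i'$, and $1$ elsewhere, relative to normalized volume on $S$. Then lift it to $M_t$. This law satisfies (ii). The regression function is $c_1f_t$.

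**The predictors do not reveal $\omega_j$.** Condition on the prior variables outside block $j$. Record which set $C_i\cup C_i'$, if any, contains each foot point. The law of this record does not depend on the prior variables. The probability that some set receives more than $q$ points is at most
$$Cr^{-d}(CNr^d)^{q+1}\le C'N^{1-q\theta}\to0.$$

Given the record and $\omega_j$, different sites contribute independently. Suppose that a site receives $k\le q$ points. The likelihood that a specified $k'$ of them fall in $C_i$, and the rest in $C_i'$, is proportional to
$$\rho_i^{k'}(2-\rho_i)^{k-k'}.$$
If $k'\ge1$, this polynomial has no constant term. By (A.11), its integral against either measure in (A.12) does not depend on $\omega_j$. So it does not matter that these points may show whether the bump is present. If $k'=0$, the bump is not seen and the polynomial is integrated against $|\mu|$.

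Thus the laws of the predictors under $\omega_j=\pm1$ are at total variation distance $o(1)$.

**The responses do not reveal $\omega_j$ either.** Consider an auxiliary experiment with the same predictors, in which the responses have mean $c_1f_{t^{(j)}}$ evaluated at the foot points. This function depends only on the other blocks. So the auxiliary laws under $\omega_j=\pm1$ are also at distance $o(1)$.

Given all prior variables, the Kullback–Leibler divergence between the true and auxiliary experiments is at most $Cn\|f_t-f_{t^{(j)}}\|^2_{L^2}$. By (A.7) and (A.10), its average over $j$ tends to zero. Pinsker's inequality now shows that any tests of the signs have error probability at least $1/2-o(1)$ on average over $j$.

**An accurate estimator would reveal $\omega_j$.** Let $\bar T_j=\frac12\sum_iw_i$, summed over all sites of block $j$. By (A.6), (A.10) and (A.12),
$$\bar T_j\asymp\eta L^d,\qquad E(T_j\mid\omega_j)=(1+\omega_j\mu_0)\bar T_j,\qquad\operatorname{Var}(T_j\mid\omega_j)=o(\eta^2L^{2d}).$$
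Given an estimator $\hat f$, guess $\omega_j$ by the sign of
$$\begin{aligned}I_j(\hat f/c_1-f_0)-\bar T_j={}&\omega_j\mu_0\bar T_j+\{T_j-E(T_j\mid\omega_j)\}\\&+\{I_j(f_t-f_0)-T_j\}+I_j(\hat f/c_1-f_t).\end{aligned}$$
If the guess is wrong, one of the last three terms is at least $\mu_0\bar T_j/3$ in absolute value. For the two terms in braces this has average probability $o(1)$, by Chebyshev's inequality and (A.8).

By (A.5), the event
$$\|\hat f-c_1f_t\|^2_{L^2(A_j)}\ge c\eta^2L^{d+2}$$
therefore has average probability at least $1/2-o(1)$. The rings $A_j$ are disjoint subsets of $M_t$. Summing over the $J\asymp L^{-d}$ rings bounds the Bayes risk below by $c\eta^2L^2$. This completes the proof of Theorem 2.1. $\square$

For Remark 3, take $L=c_0n^{-1/d}$, $r=L/10$ and one site per block, occupied exactly when $\omega_j=1$. Let $P$ be uniform on $M_t$. Changing one sign changes the law of all the predictors by at most $CnL^d\le1/4$ in total variation, if $c_0$ is small. The last two steps apply with $\mu_0=1$ and error probability at least $3/8-o(1)$. They give the bound $c\eta^2L^2\asymp n^{-2\nu/d}$.

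### A.5. Proof of Theorem 2.2

**(a)** It is enough to show that, for each $\sigma<\min(s,\nu)$, piecewise polynomials of some fixed degree approximate $f$ within $Ch^\sigma$ in $L^2(M)$. Indeed, Theorem 11.3 of [13] bounds the risk of clipped least squares in a $K$-dimensional space by $CK(\log n)/n$ plus eight times the squared approximation error. At most $Ch^{-d}$ cubes meet $M$, and the logarithm is absorbed by slightly increasing $\sigma$.

Take $\theta$ small, $\ell=h^{1-\theta}$, and an integer $q\ge\nu/\theta$. Let $u_0$ be the part of the expansion of $f$ with $1+\lambda\le\ell^{-2(1-\theta)}$, and put $u_j=(-\Delta_M)^ju_0$. In norms on $M$,
$$\|f-u_0\|\le A\ell^{(1-\theta)s},\qquad\ell^{2q}\|u_q\|\le A\ell^\nu,\qquad\ell^i\|u_0\|_{H^i}\le A\ell^{\min(s,1)}\quad(i\ge1).\tag{A.13}$$

For $x\in M$, let $\tilde M$ be the graph of the Taylor polynomial of $F_x$ of degree $\lceil\alpha\rceil-1$. On a fixed ball about $x$ in $\mathbb R^D$, let $z(\cdot)$ be the $T_xM$ coordinate of the nearest point of $\tilde M$. The derivatives of $z$ of each order are bounded uniformly.

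Within distance $C\ell$ of $x$, the two manifolds are $O(\ell^\alpha)$ apart and their tangent spaces make an angle $O(\ell^{\alpha-1})$. The derivative of the nearest point map is the tangent projector of $\tilde M$, up to an error of the order of the distance to $\tilde M$. So $z$ is a chart of $M$ onto $B=\{|z|<\ell\}$. In this chart the metrics of $M$ and $\tilde M$ differ by
$$O(\ell^\alpha+\ell^{2\alpha-2})=O(\ell^\kappa).$$

Set $v_q=0$. For $j=q-1,\dots,0$, solve $-\Delta_{\tilde M}v_j=v_{j+1}$ in $B$, with $v_j=u_j$ on the boundary. Test the equations for $u_j$ and $v_j$ against $v_j-u_j$, and use Poincaré's inequality. In $L^2(B)$ norms this gives
$$\|v_j-u_j\|_B\le C\ell^2\|v_{j+1}-u_{j+1}\|_B+C\ell^\kappa\big(\ell\|\nabla u_j\|_B+\ell^2\|u_{j+1}\|_B\big).$$
Let $x$ range over a maximal $\ell/10$-separated subset of $M$, so that the patches have bounded overlap. Iterating the last inequality and using (A.13),
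$$\Big(\sum_B\|v_0-u_0\|_B^2\Big)^{1/2}\le C\ell^{\kappa+\min(s,1)}.$$
In particular $\sum_B\|v_0\|_B^2\le C$.

On each patch $\Delta_{\tilde M}^qv_0=0$. Interior elliptic estimates, rescaled from the unit ball, give
$$|D^iv_0|\le C_i\ell^{-i-d/2}\|v_0\|_B\qquad\text{on }|z|\le\ell/2.$$
For small $h$, each cube meeting $M$ lies in $B(x,\ell/4)$ for one of the chosen $x$. On that cube use a degree $k$ Taylor polynomial of the ambient function $v_0\circ z$. Its error is at most $C(h/\ell)^{k+1}\ell^{-d/2}\|v_0\|_B$. The total $L^2(M)$ error is thus at most
$$C\big(\ell^{(1-\theta)s}+\ell^{\kappa+\min(s,1)}+h^{\theta(k+1)}\big).$$
This is at most $Ch^\sigma$ if we first take $\theta$ small and then $k$ large.

**(b)** We use a counting argument in the manner of [18]. In Section A.3 take $r=L/10$, one site per block, and the uniform law on $M_t$. Let $\omega\in\{0,1\}^J$ list the occupied sites. Define
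$$\Psi(u)=\big(I_j(u/c_1-f_0)/w_j\big)_{j\le J}.$$
By (A.5), (A.6) and (A.8), for small $L$,
$$|\Psi(c_1f_t)-\omega|\le\sqrt J/10,\qquad|\Psi(u)-\Psi(u')|\le C\sqrt J\,L^{-\nu}\|u-u'\|_{L^2(\cup A_j)}.$$

A class bounded by $1$ with pseudo-dimension at most $m$ has a $\delta$-net of size at most $(C/\delta)^{Cm}$ in $L^2$ of any probability measure [13, Theorem 9.4]. Suppose that every $c_1f_t$ is within $\delta=c_2L^\nu$ of $\mathcal G$, with $c_2$ small. Then $\{0,1\}^J$ is covered by $(C/\delta)^{Cm}$ Euclidean balls of radius $\sqrt J/5$.

Two vertices in one such ball differ in at most $4J/25$ places. By Hoeffding's inequality, a ball contains at most a fraction $e^{-J/5}$ of the vertices. Hence $J\le Cm\log J$. This is false when $L^{-d}$ is a large enough multiple of $m\log m$, which proves (b). Note that only the restriction of $\mathcal G$ to the ellipsoid was used.

**(c)** On the ellipsoid, the possible values of $\hat f_{k,h}$ form a class of pseudo-dimension at most $m=C(1+h^{-d})$. By the proof of (b), the maximum risk is at least $c(m\log m)^{-2\nu/d}$.

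Next let $f$ be constant, with a smooth prior on a small interval. The estimate in a cube holding $n_0$ labeled points uses only their responses. By the van Trees inequality, its conditional Bayes risk is at least $c/(1+n_0)$. Each cube has probability at most $Ch^d$, so Jensen's inequality gives risk at least $c/(1+nh^d)$.

For every $h$, the larger of these two bounds is at least $c(n\log n)^{-2\nu/(2\nu+d)}$. $\square$

### A.6. Proof of Theorem 2.3

For the upper bound, let $\hat e$ consist of the first $m$ eigenfunctions of the pilot manifold $S$, composed with $\pi$. We use the notation of Section A.2. By min–max, $\lambda_{m+1}(M)\le C$ and $\lambda_{m+1}(S)\ge\lambda_m(M)+\gamma/2$ for large $N$.

For $i\le m$ put $v=Qe_i$. The eigenvalue equation on $M$ and (A.2) give
$$c\|v\|_1^2\le\mathcal E_S(e_i,v)-(1+\lambda_i(M))\langle e_i,v\rangle_S\le C\eta\|v\|_1 .$$
So $e=U'\hat e+O(\eta)$ in $L^2$, for some matrix $U'$. By (A.2), $U'U'^T=I+O(\eta)$. Thus $U'$ is within $O(\eta)$ of an orthogonal matrix, and the loss is $O(\eta^2)$.

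For the lower bound, return to the ellipsoid $S$. Use the prior of Section A.4 with no responses and with $L=N^{-\theta}$. For large $N$, every $M_t$ has a gap of at least $\gamma$. The argument there shows that any estimator of $f_t$ has Bayes risk at least $c\eta^2L^2$.

Given $\hat e$, form
$$\hat f(x)=\Big\langle\hat e(x),\int_{S\setminus O}\hat e\,g\Big\rangle ,$$
and clip it at the uniform bound for $f_t$. Set it to zero if the integral does not exist. If $\hat e=Ue$ with $U$ orthogonal, this returns exactly $f_t$. It follows that $\|\hat f-f_t\|^2_{L^2(M_t)}$ is at most $C$ times the loss of $\hat e$. Hence
$$R_{m,\gamma}(N)\ge c\,N^{-2\kappa(1+\theta)/d-2\theta}.$$
Since $\theta>0$ can be taken arbitrarily small, the theorem follows. $\square$
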